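\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\bar{\mathbb Q}_\ell}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\sS}{\mathscr S}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\pf}{\mathrm{perf}}
\newcommand{\ctop}{c_{\mathrm{top}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Proportionality for the inertia action]{Hirzebruch proportionality for the inertia action on Shimura varieties with parahoric level}
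\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the virtual representation of inertia on the cohomology of a compact Shimura variety of abelian type with parahoric level at an odd prime: it is a multiple of the cohomology of the compact dual. This gives closed formulas for the Swan conductor and for the degree of the semi-simple local zeta function.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider the Shimura surface attached to a totally indefinite quaternion division algebra over a real quadratic field. Let $p$ be an odd prime which ramifies in the field and at which the algebra is split, and take the level at $p$ to be maximal. The reduction modulo $p$ has finitely many ordinary double points, and inertia acts on each vanishing cycle by a quadratic character. Eichler's mass formula counts these points, and Siegel's volume formula gives the Euler number of the surface. The first number turns out to be one quarter of the second. The quadratic character also makes up one quarter of the cohomology of the compact dual, which is a form of $\mathbb P^1\times\mathbb P^1$.

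Over $\mathbb C$, Hirzebruch \cite{Hir58} showed that the Chern numbers of a compact Shimura variety are proportional to those of its compact dual. Wedhorn and Ziegler \cite{WZ} gave an algebraic proof in the Hodge type case, working modulo a prime of good reduction. The purpose of this paper is to show that at a prime of parahoric level the proportionality respects the action of inertia. The group may be wildly ramified and need not be quasi-split.

\subsection{Formulation of the main result}\label{form}
Let $(\mathbf G,X)$ be a Shimura datum of abelian type such that $\mathbf G^\ad$ is anisotropic over $\Q$. Let $p>2$ be a prime, let $\cG$ be a parahoric $\Z_p$-model of $G=\mathbf G_{\Q_p}$, and let $K=\cG(\Z_p)K^p$ with $K^p$ sufficiently small. Let $E$ be the completion of the reflex field at a place above $p$, with inertia group $I_E$. The Shimura variety $\Sh_K$ is smooth and projective over $E$, say of dimension $d$. We denote by $\sS$ its $\cO_E$-model constructed by Kisin, Pappas and Zhou \cite{KP18,KPZ}.

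Let $\{\mu\}$ be the associated class of minuscule cocharacters, and let $M$ be the local model for $(G,\{\mu\},\cG)$. Its generic fiber $\check X$ is a flag variety of $G_E$, and is an $E$-form of the compact dual of $X$. Put
\[
c_K=\chi(\Sh_{K,\bar E})/\chi(\check X_{\bar E}).
\]
By \cite{Hir58} this is the integer $\chi(\Sh_K,\cO)$, which is non-zero of sign $(-1)^d$.

Fix a prime $\ell\neq p$. Let $V_{\{\mu\}}$ be the representation of $\widehat G\rtimes \mathrm{Gal}(\bar E/E)$ of highest weight $\{\mu\}$. Its restriction to $1\rtimes I_E$ is isomorphic to $H^*(\check X_{\bar E},\Ql)$ by \cite[Cor 3.12]{HR21}. It is the permutation representation on the Weyl orbit of $\mu$.

\medskip
\noindent\textbf{Main Theorem.} {\it Let $\cL$ be a lisse $\Ql$-sheaf on $\sS$, for example an automorphic local system. For every $\gamma\in I_E$,
\[
\sum_i(-1)^i\tr\bigl(\gamma\,|\,H^i(\Sh_{K,\bar E},\cL)\bigr)\;=\;c_K\cdot\rk(\cL)\cdot\tr\bigl(\gamma\,|\,V_{\{\mu\}}\bigr).
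\]}

What was known in this generality concerns the size of the image of inertia. Pappas and Zhu \cite[\S10]{PZ13} proved for tame groups that the action on nearby cycles becomes unipotent over a splitting field, and Kisin and Pappas \cite[\S4.7]{KP18} transferred this to Shimura varieties. The Main Theorem gives the virtual multiplicity of each irreducible representation of $I_E$.

\subsection{Relation to the test function conjecture}
Haines and Richarz \cite{HR21} identified the semi-simple trace of Frobenius on the nearby cycles of $M$ with a central function defined by $V_{\{\mu\}}$. This was extended to all groups in \cite{AGLR}. These results are local. To pass from them to $\Sh_K$ by the Langlands--Kottwitz method, one has to describe the points modulo $p$ and stabilize the resulting sum. The expected answer \cite{Ko90} has a stable term built from $V_{\{\mu\}}$, and endoscopic terms built from proper pieces of it. In these terms the Main Theorem says that on inertia only the shape of the stable term survives. Our proof uses neither a count of points nor a trace formula.

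\begin{rmk}
This falls short of the goal behind \cite{HR21}, which is the automorphic description of the whole zeta function. We determine the degree and the wild conductor of the semi-simple local factor, but not its Frobenius eigenvalues, and not the monodromy operator. Deeper level, non-compact Shimura varieties and the prime $2$ are not treated.
\end{rmk}

\subsection{Strategy of proof}
Let $k$ be the residue field of $\bar E$, and let $Y=M_k$. The finitely many $\cG_k$-orbits $O\subset Y$ index the Kottwitz--Rapoport strata $\sS_O\subset \sS_k$, and the nearby cycles are constant along these. There are three steps.\smallskip\\
{\it a\textup{)} Compute the trace of inertia on the stalks of the nearby cycles.}\smallskip\\
{\it b\textup{)} Express $\chi_c(\sS_O)$ as the degree of a class pulled back from the equivariant homology of $Y$.}\smallskip\\
{\it c\textup{)} Show that the Frobenius structure on $\sS_k$ determines all such degrees up to one constant.}\smallskip

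We use the notation of \S\ref{notation}. The torus fixed points $Y^S$ form a subset of $\widetilde W/W_\cG$, where $\widetilde W$ is the Iwahori--Weyl group. Each orbit $O$ corresponds to a double coset $\widetilde W_O\subset\widetilde W$ of $W_\cG$, with $O^S=\widetilde W_O/W_\cG$. We call $O$ a \emph{translation orbit} if $\widetilde W_O$ contains a translation. Step a) is the following counterpart for inertia of the test function theorem. It is proved by the method of \cite{HR21}, namely hyperbolic localization.

\medskip
\noindent\textbf{Theorem A.} {\it For $\gamma\in I_E$ and $w\in Y^S$, the alternating trace of $\gamma$ on the stalk $\Psi_M(\Ql)_w$ is the number of points of $\check X^T(\bar E)$ which are fixed by $\gamma$ and specialize to $w$. It vanishes unless $w$ lies in a translation orbit.}
\medskip

For $w\in\widetilde W$ with image $\bar w$ in the finite Weyl group, put
\[
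\delta(w)=\det\bigl(1-\bar wF\,|\,X^*(S_k)\bigr)^{-1},
\]
where $F$ is the Frobenius. Up to sign, $\delta(w)^{-1}$ is the order of a finite torus. Steps b) and c) give the following formula.

\medskip
\noindent\textbf{Theorem B.} {\it For every $\cG_k$-orbit $O\subset Y$,
\[
\chi_c(\sS_O)=c_K\cdot\frac{\sum_{w\in\widetilde W_O}\delta(w)}{\sum_{w\in W_\cG}\delta(w)}.
\]
In particular, $\chi_c(\sS_O)=c_K\cdot|O^S|$ for every translation orbit.}
\medskip

The last assertion is the one we need. When $G$ is ramified, the translation orbits can have different dimensions, so that it compares the Euler numbers of strata of quite different nature.

\medskip
\noindent\textbf{Example.} For the surface above there are two orbits, both of them translation orbits. The open one has two fixed points and the closed one is a point. Thus there are $c_K$ double points, while $\chi(\Sh_K)=4c_K$.

For a Shimura curve with Iwahori level, the closed orbit is not a translation orbit. If the quaternion algebra is split at $p$, then $F=p$ on the root lattice, and Theorem B gives $c_K(1-p)/(1+p)$ supersingular points. If it is ramified at $p$, then $F=-p$, and we get $c_K(1+p)/(1-p)$ double points. This is the number of edges of a $(p+1)$-regular graph of Euler number $c_K$, as it must be by $p$-adic uniformization.
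\medskip

Theorem B is an affine analogue of the formula of Deligne and Lusztig \cite[Thm 7.1]{DL76} for the Euler characteristic of their varieties. In b) we use logarithmic tangent bundles on Demazure resolutions, as is done for Schubert cells in \cite{AM16}. The use of Frobenius to produce relations among Chern classes goes back to van der Geer \cite{vdG99} and to \cite{WZ} in the case of good reduction. In c) we let equivariant homology classes act on polynomials, as in the nil-Hecke ring of Kostant and Kumar \cite{KK86}. Our point is that the degree map of $\sS_k$ is, up to a constant, the Frobenius-twisted trace of this action. Translations act trivially on polynomials, and this is the reason for the Main Theorem.

\subsection{Other results}
Let $E_1,\dots,E_m$ be the extensions of $\breve E$ corresponding to the orbits of $I_E$ on the Weyl orbit of $\mu$. Let $e_j$ be the degree of $E_j/\breve E$, and let $\mathfrak d_j$ be the valuation of its discriminant. Write $H^i=H^i(\Sh_{K,\bar E},\Ql)$. The semi-simple local zeta function is
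\[
Z^{\mathrm{ss}}(u)=\prod_i\det\bigl(1-u\Phi\,|\,(H^{i,\mathrm{ss}})^{I_E}\bigr)^{(-1)^{i+1}},
\]
where $\Phi$ is a geometric Frobenius and $H^{i,\mathrm{ss}}$ is the semi-simplification.

\medskip
\noindent\textbf{Corollary.} {\it
i\textup{)} The rational function $Z^{\mathrm{ss}}(u)$ has degree $-c_K\,m$.\smallskip\\
ii\textup{)} The Swan conductor $\Sw(\Sh_K)=\sum_i(-1)^i\Sw(H^i)$ equals $c_K\sum_j(\mathfrak d_j-e_j+1)$.\smallskip\\
iii\textup{)} The Artin conductor of $\sS$, defined as in \cite{Bl87}, is
\[
\chi(\Sh_{K,\bar E})-\chi(\sS_k)+\Sw(\Sh_K)=c_K\Bigl(m+\sum_j\mathfrak d_j-\frac{\sum_O\sum_{w\in\widetilde W_O}\delta(w)}{\sum_{w\in W_\cG}\delta(w)}\Bigr).
\]
iv\textup{)} If $\gamma\in I_E$ acts unipotently on all $H^i$, then it acts trivially on $V_{\{\mu\}}$. Hence $\Sh_K$ can acquire semistable reduction over a finite extension $L/\breve E$ only if $L$ contains all $E_j$.\smallskip\\
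v\textup{)} If $\cL$ is an automorphic local system of regular highest weight, then the semi-simplification of the $I_E$-representation $H^d(\Sh_{K,\bar E},\cL)$ is a direct sum of $|c_K|\rk(\cL)$ copies of $V_{\{\mu\}}$.}

\subsection{Overview} In \S\ref{recall} we list what we need about local and integral models. Theorem A is proved in \S\ref{local}. In \S\ref{homology} we carry out step c), which concerns only the local model. Step b) is done in \S\ref{strata}. The Main Theorem, Theorem B and the Corollary are deduced in \S\ref{proof}.

\subsection{Notation}\label{notation}
A breve denotes the completed maximal unramified extension. Let $S\subset G$ be a maximal $\breve\Q_p$-split torus, defined over $\Q_p$, whose apartment contains the facet of $\cG$. Its centralizer $T$ is a maximal torus. The torus $S$ extends to a $\Z_p$-torus in $\cG$, and $S_k$ is a maximal torus of $\cG_k$. We fix a Borel subgroup $B\subset\cG_k$ containing $S_k$, and write $\mathfrak b\subset\mathfrak g$ for the Lie algebras.

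The Iwahori--Weyl group $\widetilde W$ of $G$ over $\breve\Q_p$ is an extension of the finite Weyl group $W_0$ by the group of translations, which is the group of inertia coinvariants of $X_*(T)$. The finite subgroup $W_\cG\subset\widetilde W$ attached to $\cG$ is the Weyl group of $(\cG_k,S_k)$. We let $F$ be the endomorphism of $X^*(S_k)$ given by pullback along the Frobenius endomorphism of the $\mathbb F_p$-torus $S_{\mathbb F_p}$. Then $F/p$ has finite order and normalizes $W_0$ and $W_\cG$. We let $N$ be the order of the finite group generated by $W_0$ and $F/p$.

Cohomology and Borel--Moore homology have coefficients in $\Ql$, and Tate twists are trivialized over $k$. The trace of an endomorphism of a complex is the alternating trace on its cohomology.

\section{Recollections on local and integral models}\label{recall}

\subsection{Local models}\label{localmodels}
The scheme $M$ is normal, flat and projective over $\cO_E$. It carries an action of $\cG$, and $Y=M_k$ is reduced and connected. In the abelian type case with $p>2$, it has two descriptions, which agree by \cite[\S3]{KPZ}, see also \cite{AGLR}. We need both.\smallskip

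(L1) By the construction of \cite{PZ13,Lev16}, the variety $Y$ is a union of normal Schubert varieties in a power series affine flag variety. The groups $\cG_k$ and $B$ act through quotients of a parahoric and an Iwahori group. Thus the $B$-orbits are affine spaces $C_w$, indexed by their unique $S$-fixed points $w\in Y^S\subset\widetilde W/W_\cG$. The stabilizers in $\cG_k$ of points of $Y$ are connected.

The Demazure resolution \cite[\S8]{PR08} gives a $B$-equivariant map $D_w\to Y$. Here $D_w$ is an iterated $\mathbb P^1$-bundle with finitely many $S$-fixed points. It contains $C_w$ as the complement of a simple normal crossings divisor $\partial D_w$ with $B$-stable components. Note that a subgroup of the Iwahori group which acts trivially on $C_w$ acts trivially on $D_w$.\smallskip

(L2) The scheme $M$ represents the local model of Scholze and Weinstein \cite[\S21.4]{SW20} inside the Beilinson--Drinfeld Grassmannian $\mathrm{Gr}_\cG$. The perfection $Y^\pf$ is thereby identified with the admissible locus in the Witt vector affine flag variety of $\cG$, equivariantly for the positive loop group $L^+\cG$, cf.\ \cite{AGLR}.\smallskip

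The variety $Y$ with its orbits, and the quotient of sums in Theorem B, are unchanged on passing to the adjoint group. Indeed, $W_0$ acts trivially on the central part of $X^*(S_k)_\Q$, so this part multiplies all $\delta(w)$ by the same factor.

\subsection{Integral models}\label{integralmodels}
Let $\cG^\ad$ be the (connected) parahoric model of $G^\ad$ associated with $\cG$. By \cite[Thm 1.1.2, Cor 1.1.3]{KPZ} there is a local model diagram
\begin{equation}\label{diagram}
\sS\overset{\pi}{\longleftarrow}\widetilde\sS\overset{q}{\longrightarrow}M,
\end{equation}
in which $\pi$ is a $\cG^\ad$-torsor and $q$ is smooth and equivariant. The stratum $\sS_O$ is $\pi(q^{-1}(O))$.

We say that we are in the \emph{Hodge case} if $(\mathbf G,X)$ is of Hodge type and satisfies the assumptions of \cite[Thm 7.1.3]{KPZ}, which include the existence of a very good Hodge embedding. In this case \eqref{diagram} is induced from a diagram in which $\pi$ is a $\cG$-torsor, and we use the latter instead. It has the following properties.\smallskip

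(H1) There is an abelian scheme over $\sS$, with first de Rham cohomology $\mathcal V$. The torsor $\widetilde\sS$ is a reduction of the frame bundle of $\mathcal V$, defined on the generic fiber by horizontal tensors. The local model is a closed subscheme of a Grassmannian, and $q$ records the Hodge filtration. The completion of $\sS_{\cO_{\breve E}}$ at a $k$-point is a closed formal subscheme of the deformation space of the $p$-divisible group at that point.

For stabilizer level this is \cite[\S4.2]{KP18}, as corrected and extended in \cite[\S7.1]{KPZ}. The model with parahoric level is finite \'etale over the one with stabilizer level, and its torsor is a reduction of the pulled back torsor \cite{DvHKZ}.\smallskip

(H2) The diagram is a scheme-theoretic local model diagram in the sense of \cite[Def 4.9.1]{PR24}, by \cite[Thm II]{DvHKZ}. We use only what this says on the special fiber. Let $\sigma$ be the absolute Frobenius. On $\sS_k^\pf$ there is a Witt vector shtuka, that is, an $L^+\cG$-torsor $\cP$ with a modification $\sigma^*\cP\dashrightarrow\cP$. The torsor $\widetilde\sS_k^\pf$ is the reduction of $\sigma^*\cP$ modulo $p$, and $q$ records the position of $\cP$ relative to $\sigma^*\cP$.\smallskip

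The general case is built from the Hodge case in \cite[\S4.6]{KP18} and \cite[\S7]{KPZ}. That construction gives the following.\smallskip

(H3) Every connected component of $\sS_k$ has a finite \'etale cover by a connected component of the geometric special fiber of a model in the Hodge case with the same adjoint data. The cover is compatible with the maps to $[\cG_k^\ad\backslash Y]$.\smallskip

Since $\mathbf G^\ad$ is anisotropic, $\sS$ is proper over $\cO_E$. In the Hodge case this is proved in \cite{MP19}, and the general case follows from the same construction.

\subsection{Euler characteristics}
We use three standard facts about varieties over $k$.\smallskip

(E1) If $\Gm$ acts on $Z$, then $\chi_c(Z)=\chi_c(Z^{\Gm})$.\smallskip

(E2) If $Z$ is smooth and proper, and $D\subset Z$ is a simple normal crossings divisor, then $\chi_c(Z\setminus D)=\int_Z\ctop(T_Z(-\log D))$.\smallskip

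(E3) If $Z$ is proper, $U\subset Z$ is locally closed, and $\cL$ is lisse of constant rank on all of $Z$, then $\chi_c(U,\cL)=\rk(\cL)\chi_c(U)$. In particular, $\chi_c(f^{-1}U)=\deg(f)\chi_c(U)$ for a finite \'etale cover $f$ of $Z$.\smallskip

The last fact follows by reduction modulo $\ell$ from Deligne's theorem that \'etale locally isomorphic constructible sheaves on a proper variety have the same Euler characteristic \cite[\S2]{Ill81}.

\section{The inertia action on nearby cycles}\label{local}

Write $\Psi_M=\Psi_M(\Ql)$. This is a complex on $Y$ on which $I_E$ acts by automorphisms. By smooth base change its cohomology sheaves are $\cG_k$-equivariant, compatibly with $I_E$. The stabilizers are connected, so these sheaves, together with their $I_E$-actions, are constant on each orbit. For $\gamma\in I_E$ we write $t_\gamma(y)$ for the trace of $\gamma$ on the stalk at $y$, and $t_\gamma(O)$ for its common value on an orbit $O$. By additivity of traces, for every locally closed $Z\subset Y$ we have
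\begin{equation}\label{additive}
\tr\bigl(\gamma\,|\,R\Gamma_c(Z,\Psi_M)\bigr)=\sum_Ot_\gamma(O)\,\chi_c(Z\cap O).
\end{equation}
An orbit $O$ is a union of $|O^S|$ affine spaces. Taking $Z=Y$ and using the properness of $M$, we get
\begin{equation}\label{flagtrace}
\tr(\gamma\,|\,V_{\{\mu\}})=\sum_Ot_\gamma(O)\,|O^S|.
\end{equation}

\begin{proof}[Proof of Theorem A]
We work over $\cO_{\breve E}$. Choose a cocharacter $\Gm\to S$ on which no root vanishes. Its centralizer in $G$ is $T$. The fixed scheme $M^0$ of the resulting action on $M$ has the geometric fibers $\check X^T$ and $Y^S$ as sets. It is proper with finite fibers, hence finite.

For a fixed point $w\in Y^S$ (resp.\ $x\in\check X^T(\bar E)$), let $Y^+_w$ (resp.\ $\check X^+_x$) be its attracting locus. The action is Zariski locally linearizable, because $M$ is normal and projective. By a theorem of Richarz \cite[Thm 3.3]{Ri19}, restated in \cite[Thm 6.1]{HR21}, nearby cycles of $\Gm$-equivariant complexes commute with hyperbolic localization. On the stalk at $w$ this is an $I_E$-equivariant isomorphism
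\[
R\Gamma_c(Y^+_w,\Psi_M)\;\simeq\;\bigoplus_{x\mapsto w}R\Gamma_c(\check X_x^+,\Ql),
\]
where $x$ runs over the points of $\check X^T(\bar E)$ which specialize to $w$.

Each $\check X^+_x$ is an affine space. Its cohomology is a Tate twist of $\Ql$ in even degree, on which the stabilizer of $x$ in $I_E$ acts trivially. So the trace of $\gamma$ on the right is the number of $x\mapsto w$ fixed by $\gamma$. The only $\Gm$-fixed point of $Y_w^+$ is $w$. By (E1) and \eqref{additive}, the trace on the left is $t_\gamma(w)$. This proves the first assertion.

Let $\mathcal T\subset\cG$ be the connected N\'eron model of $T$. Under (L2), each point of $\check X^T(\bar E)$ is given by a cocharacter of $T$, and so comes from $\mathrm{Gr}_{\mathcal T}$. By \cite[Prop 21.3.1]{SW20} it extends to an integral point of $\mathrm{Gr}_{\mathcal T}$. Its specialization therefore lies in the image of $T(\breve\Q_p)$, and is the class of a translation. This proves the second assertion.
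\end{proof}

\section{A twisted trace on equivariant homology}\label{homology}

\subsection{Two actions of the invariants}
Let $R=H^*_S(\mathrm{pt})$ be the symmetric algebra on $X^*(S_k)\otimes\Ql$, graded by polynomial degree. Let
\[
A=R^{W_\cG}=H^*_{\cG_k}(\mathrm{pt})=\Ql[x_1,\dots,x_n],
\]
with $x_i$ homogeneous of degree $d_i\geq1$. The endomorphism $F$ extends to a graded automorphism of $R$ which preserves $A$.

Let $\cH=H^{\cG_k}_*(Y)$ be the equivariant Borel--Moore homology. We grade it so that the class of an invariant subvariety of dimension $j$ lies in $\cH_{2j}$. Since $Y$ is paved by the affine spaces $C_w$, its ordinary homology is even. Hence $H^S_*(Y)$ is free over $R$, the module $\cH=H_*^S(Y)^{W_\cG}$ is finite free over $A$, and
\begin{equation}\label{free}
\cH/(x_1,\dots,x_n)\cH=H_*(Y).
\end{equation}
By the localization theorem,
\begin{equation}\label{localization}
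\cH\subset H^S_*(Y)\subset\bigoplus_{w\in Y^S}\mathrm{Frac}(R)\cdot[w].
\end{equation}
For an orbit $O$ we define the $W_\cG$-invariant class
\[
e_O=\sum_{w\in O^S}[w]\in\cH_0.
\]

By (L2), the stack $[L^+\cG\backslash Y^\pf]$ classifies modifications $\cP_0\dashrightarrow\cP_1$ of $L^+\cG$-torsors of bounded type, where $\cP_0$ is the torsor defining the quotient. Taking characteristic classes of $\cP_0$ and $\cP_1$ modulo $p$ gives two ring homomorphisms
\[
l,\,r\colon A\longrightarrow H^*_{L^+\cG}(Y^\pf)=H^*_{\cG_k}(Y).
\]
The equality holds because perfection, and extension of the group by a connected unipotent group, do not change equivariant cohomology. The map $l$ is the usual $A$-algebra structure. At the fixed point $w$, an element $s\in S$ acts on the fiber of $\cP_1$ through $w^{-1}sw$. Therefore
\begin{equation}\label{restrictions}
l(x)|_w=x,\qquad r(x)|_w=\bar w(x)\qquad(x\in A,\ w\in Y^S).
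\end{equation}

\subsection{The space of twisted coinvariants}
We introduce a parameter $z$, which will be specialized to $1$ at the end. Let
\[
\Omega=\Ql\bigl[z,(1-(pz)^N)^{-1}\bigr],\qquad f_i=l(x_i)-z^{d_i}\,r(Fx_i).
\]
The $f_i$ act on $\cH\otimes\Omega$ by cap product. Let $Q$ be the part of homological degree $0$ of
\[
(\cH\otimes\Omega)/(f_1,\dots,f_n)(\cH\otimes\Omega).
\]

\begin{lem}\label{rankone}
The $\Omega$-module $Q$ is free of rank one.
\end{lem}
\begin{proof}
The module $Q$ is finitely generated over the principal ideal domain $\Omega$. It is enough to show that its fiber at each $z\in\Ql$ with $(pz)^N\neq1$ has dimension one. Fix such a $z$.

Regard $\cH$ as a graded $A\otimes A$-module through $(l,r)$. It is finite free over the first factor, so it is Cohen--Macaulay of dimension $n$. Put $\mathfrak s=\Spec R$. By \eqref{localization} and \eqref{restrictions}, the support of $\cH$ is contained in the union of the images of the finite maps
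\[
\mathfrak s\longrightarrow\mathfrak s/W_\cG\times\mathfrak s/W_\cG,\qquad t\longmapsto(t,\bar w^{-1}t)\qquad(w\in Y^S).
\]
Suppose that all $f_i$ vanish at the image of $t$. Let $F^\vee$ be the transpose of $F$. Then $x_i(t)=x_i(zF^\vee\bar w^{-1}t)$ for all $i$, so $t=z\,uF^\vee\bar w^{-1}t$ for some $u\in W_\cG$. The $N$-th power of $z\,uF^\vee\bar w^{-1}$ is the scalar $(pz)^N\neq1$, and hence $t=0$.

Thus $f_1,\dots,f_n$ is a homogeneous system of parameters for the Cohen--Macaulay module $\cH$, and so it is a regular sequence. The Hilbert series of the quotient then depends only on the degrees $d_i$, and is the same as for $z=0$. By \eqref{free} the quotient for $z=0$ is $H_*(Y)$. As $Y$ is proper and connected, $H_0(Y)$ has dimension one.
\end{proof}

\subsection{The trace}
For $a\in\cH_{2j}$, define a linear map
\[
D_a\colon A\to A,\qquad D_a(x)=\int_Yr(x)\cap a,
\]
where $\int_Y$ is the equivariant push forward to a point. It sends the graded piece $A_m$ to $A_{m-j}$. Writing $x$ also for multiplication by $x$, we have
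\begin{equation}\label{bimodule}
D_{l(x)\cap a}=x\circ D_a,\qquad D_{r(x)\cap a}=D_a\circ x.
\end{equation}
For $a\in\cH_0$ put
\[
\Tr(a)=\sum_{m\geq0}z^m\tr(D_a\circ F\,|\,A_m)\in\Ql[\![z]\!].
\]
As $\Omega\subset\Ql[\![z]\!]$, this extends $\Omega$-linearly to $\cH_0\otimes\Omega$.

\begin{lem}\label{trace}
i\textup{)} The map $\Tr$ factors through $Q$.\smallskip\\
ii\textup{)} For every orbit $O$, the series $\Tr(e_O)$ is the element
\[
\tau_O(z)=\frac1{|W_\cG|}\sum_{w\in\widetilde W_O}\det\bigl(1-z\bar wF\,|\,X^*(S_k)\bigr)^{-1}\in\Omega.
\]
\end{lem}
\begin{proof}
i) Let $x\in A_j$ and $a\in\cH_{2j}$. We have $F\circ x=F(x)\circ F$. By the cyclicity of the trace,
\[
\tr(x\circ D_a\circ F\,|\,A_m)=\tr(D_a\circ F\circ x\,|\,A_{m-j})=\tr(D_a\circ F(x)\circ F\,|\,A_{m-j}).
\]
By \eqref{bimodule} this says that $\Tr(l(x)\cap a)=z^j\Tr(r(Fx)\cap a)$. Taking $x=x_i$ gives i).

ii) By \eqref{restrictions}, $D_{e_O}(x)=\sum_{w\in O^S}\bar w(x)$ for $x\in A$. So $D_{e_O}\circ F$ is the restriction to $A$ of the operator
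\[
\frac1{|W_\cG|}\sum_{w\in\widetilde W_O}\bar wF\colon R\to R.
\]
The image of this operator lies in $A$, because $\widetilde W_O$ is stable under left multiplication by $W_\cG$. Hence its traces on $A_m$ and on $R_m$ agree. The formula now follows from the identity $\sum_mz^m\tr(g\,|\,R_m)=\det(1-zg)^{-1}$. Finally, each $\det(1-z\bar wF)$ divides a power of $1-(pz)^N$, so it is a unit in $\Omega$.
\end{proof}

The same computation for the double coset $W_\cG$ itself gives
\[
\frac1{|W_\cG|}\sum_{w\in W_\cG}\det(1-z\bar wF)^{-1}=\sum_mz^m\tr(F\,|\,A_m)=\prod_{i=1}^n\bigl(1-\epsilon_i(pz)^{d_i}\bigr)^{-1}.
\]
Here the roots of unity $\epsilon_i$ are the eigenvalues, on a suitable choice of the $x_i$, of the automorphism induced by $F/p$. In particular $\sum_{w\in W_\cG}\delta(w)\neq0$, and we may define
\[
\nu(O)=\frac{\sum_{w\in\widetilde W_O}\delta(w)}{\sum_{w\in W_\cG}\delta(w)}.
\]
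If $O$ is a translation orbit, then $\widetilde W_O$ is a union of $|O^S|$ cosets $tW_\cG$ with $t$ a translation. Since $\delta(tw)=\delta(w)$, we obtain
\begin{equation}\label{translation}
\nu(O)=|O^S|\qquad\text{for every translation orbit $O$.}
\end{equation}

\begin{prop}\label{unique}
Let $\Lambda\colon\cH_0\to\Ql$ be a linear form such that $\Lambda(l(x)\cap a)=\Lambda(r(Fx)\cap a)$ for all $j$, all $x\in A_j$ and all $a\in\cH_{2j}$. Then there is a constant $c$ such that $\Lambda(e_O)=c\cdot\nu(O)$ for all orbits $O$.
\end{prop}
\begin{proof}
Choose a translation orbit $O'$, for example an open orbit. The map $\Tr\colon Q\to\Ql[\![z]\!]$ is non-zero because $\tau_{O'}\neq0$. By Lemma \ref{rankone} it is therefore injective. Lemma \ref{trace} now gives
\[
\tau_{O'}(z)\,e_O=\tau_O(z)\,e_{O'}\quad\text{in $Q$}.
\]
Since $p^N\neq1$, we may specialize to $z=1$. By assumption $\Lambda$ factors through $Q/(z-1)Q$. Hence $\nu(O')\Lambda(e_O)=\nu(O)\Lambda(e_{O'})$, and $\nu(O')\neq0$ by \eqref{translation}.
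\end{proof}

\section{Euler characteristics of Kottwitz--Rapoport strata}\label{strata}

In \S\S\ref{KSsec}--\ref{frobsec} we assume that we are in the Hodge case.

\subsection{The Kodaira--Spencer isomorphism}\label{KSsec}
Although $\sS$ is singular, the relative tangent sheaves $T_\pi$ and $T_q$ of the two smooth maps in \eqref{diagram} are vector bundles.

\begin{lem}\label{KS}
There is a $\cG$-equivariant isomorphism $T_q\simeq T_\pi=\mathrm{Lie}(\cG)\otimes\cO_{\widetilde\sS}$.
\end{lem}
\begin{proof}
Let $U\subset\sS$ be the smooth locus over $\cO_E$, and let $\widetilde U=\pi^{-1}(U)$. This is the preimage under $q$ of the smooth locus of $M$. The generic fiber of $\widetilde\sS$ is smooth and its special fiber is reduced. So the complement of $\widetilde U$ in the normal scheme $\widetilde\sS$ has codimension at least two, and it suffices to construct the isomorphism over $\widetilde U$.

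The Gauss--Manin connection defines a horizontal distribution on the frame bundle of $\mathcal V|_U$. By (H1), $\widetilde U$ is a smooth locally closed subscheme of this bundle. The map from the horizontal distribution to its normal bundle vanishes on the generic fiber, because the tensors are horizontal. By flatness it vanishes everywhere. We obtain a $\cG$-equivariant decomposition $T_{\widetilde U}=T_\pi\oplus H$ with $H\simeq\pi^*T_U$.

The map $dq\colon H\to q^*T_M$, followed by the inclusion into the tangent bundle of the Grassmannian, is the Kodaira--Spencer map of the abelian scheme. It is injective at points of characteristic zero, because $X$ is open in its compact dual. It is injective at $k$-points by Grothendieck--Messing theory and the last assertion of (H1). Since both bundles have rank $d$, the map $H\to q^*T_M$ is an isomorphism. Therefore $T_{\widetilde U}=T_q\oplus H$, and $T_q\simeq T_{\widetilde U}/H\simeq T_\pi$.
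\end{proof}

\subsection{A Gauss--Bonnet formula}
Let $Z$ be a connected component of $\sS_k$. Put $\widetilde Z=\pi^{-1}(Z)$ and $Z_O=Z\cap\sS_O$. The local model diagram gives a smooth map $\phi\colon Z\to[\cG_k\backslash Y]$ of relative dimension $\dim G$. Smooth pullback is a map $\phi^*\colon\cH_i\to H_i(Z)$. Since $Z$ is proper, we can define
\[
\Lambda_Z\colon\cH_0\to\Ql,\qquad\Lambda_Z(a)=\int_Z\phi^*a.
\]

\begin{prop}\label{GB}
For every orbit $O$, we have $\chi_c(Z_O)=\Lambda_Z(e_O)$.
\end{prop}
\begin{proof}
Let $\rho\colon Z'=B\backslash\widetilde Z\to Z$. This is a flag bundle whose fibers have Euler number $|W_\cG|$. Its relative tangent bundle $T_\rho$ is associated with the $B$-module $\mathfrak g/\mathfrak b$. The base change of $\phi$ is a smooth map $\phi'\colon Z'\to[B\backslash Y]$. We identify $B$-equivariant with $S$-equivariant homology.

Fix $w\in O^S$, and put
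\[
P_w=\widetilde Z\times_YD_w,\qquad Z'_w=B\backslash P_w.
\]
Torsors under $B$ are Zariski locally trivial, so $Z'_w$ is a scheme. It is proper over $Z'$. As $P_w\to D_w$ is smooth, $Z'_w$ is smooth, and $\partial D_w$ defines a simple normal crossings divisor in it. The complement of this divisor is $\phi'^{-1}(C_w)$.

On $P_w$ there are $B$-equivariant exact sequences, in which we suppress pullbacks,
\[
0\to T_q\to T_{P_w}(-\log)\to T_{D_w}(-\log)\to0,\qquad
0\to\mathfrak b\otimes\cO\to T_{P_w}(-\log)\to T_{Z'_w}(-\log)\to0.
\]
By Lemma \ref{KS}, the class of $T_{Z'_w}(-\log)$ in $K^0(Z'_w)$ is therefore $[T_{D_w}(-\log)]+[T_\rho]$. Now (E2) gives
\begin{equation}\label{logGB}
\chi_c\bigl(\phi'^{-1}(C_w)\bigr)=\int_{Z'_w}\ctop(T_\rho)\cdot\ctop\bigl(T_{D_w}(-\log)\bigr).
\end{equation}

We claim that
\[
\ctop\bigl(T_{D_w}(-\log)\bigr)\cap[D_w]=[w]\quad\text{in $H_0^S(D_w)$}.
\]
The module $H^S_*(D_w)$ is free over $R$, so this can be checked by localization. At a fixed point on $\partial D_w$, the residue along a boundary component gives a trivial quotient of the logarithmic cotangent space. So the Euler class vanishes there. At the remaining fixed point $w$, the logarithmic tangent space is the tangent space, and the local contribution is $1$. This proves the claim.

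Proper push forward commutes with smooth pullback, so \eqref{logGB} equals $\int_{Z'}\ctop(T_\rho)\cap\phi'^*[w]$. Summing over $w\in O^S$ gives
\[
\chi_c\bigl(\rho^{-1}(Z_O)\bigr)=\int_{Z'}\ctop(T_\rho)\cap\rho^*\phi^*e_O.
\]
The left side is $|W_\cG|\,\chi_c(Z_O)$. By the projection formula the right side is $|W_\cG|\,\Lambda_Z(e_O)$.
\end{proof}

\subsection{The Frobenius relation}\label{frobsec}

\begin{lem}\label{frob}
For all $x\in A$, we have $\phi^*l(x)=\phi^*r(Fx)$ in $H^*(Z)$.
\end{lem}
\begin{proof}
We may pass to the perfection. By (H2), the map $\phi$ lifts to a map $Z^\pf\to[L^+\cG\backslash Y^\pf]$ under which $(\cP_0,\cP_1)$ pulls back to $(\sigma^*\cP,\cP)$. Let $\bar\cP$ be the reduction of $\cP$ modulo $p$. It is a torsor under the $\mathbb F_p$-group $\cG_{\mathbb F_p}$. Then $\sigma^*\bar\cP$ is the push out of $\bar\cP$ along the Frobenius endomorphism of $\cG_{\mathbb F_p}$, as one sees on a cocycle. This endomorphism induces $F$ on $A$. So the characteristic class $x$ of $\sigma^*\bar\cP$ is the characteristic class $Fx$ of $\bar\cP$.
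\end{proof}

\subsection{The abelian type case}
We return to the general situation of \S\ref{form}.

\begin{thm}\label{constant}
There is a constant $c$ such that $\chi_c(\sS_O)=c\cdot\nu(O)$ for all orbits $O$.
\end{thm}
\begin{proof}
It suffices to find, for each connected component $Z$ of $\sS_k$, a constant $c_Z$ with $\chi_c(Z\cap\sS_O)=c_Z\,\nu(O)$ for all $O$.

In the Hodge case, $\Lambda_Z$ satisfies the hypothesis of Proposition \ref{unique} by Lemma \ref{frob}. The assertion then follows from Proposition \ref{GB}.

In general, (H3) gives a finite \'etale cover $f\colon Z_1\to Z$ by a component in the Hodge case, compatible with the stratifications. The numbers $\nu(O)$ are the same for both data, by \S\ref{localmodels}. Since $Z$ is proper, (E3) shows that we can take $c_Z=c_{Z_1}/\deg(f)$.
\end{proof}

\section{Application to the inertia action on cohomology}\label{proof}

\subsection{Proof of the Main Theorem and of Theorem B}
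Let $\Psi_\sS$ be the nearby cycles of $\Ql$ on $\sS$. Since $\sS$ is proper and $\cL$ is lisse on $\sS$, there is an $I_E$-equivariant isomorphism
\[
R\Gamma(\Sh_{K,\bar E},\cL)\simeq R\Gamma(\sS_k,\Psi_\sS\otimes\cL),
\]
where $I_E$ acts on the right through $\Psi_\sS$.

Smooth base change gives $\pi^*\Psi_\sS\simeq q^*\Psi_M$. The map $\pi$ is smooth and surjective with geometrically connected fibers, so $\pi^*$ is fully faithful on sheaves. Hence each cohomology sheaf of $\Psi_\sS$ is constant on $\sS_O$. Its value, as an $I_E$-representation, is the corresponding cohomology group of the stalk of $\Psi_M$ at a point of $O$. Therefore, for $\gamma\in I_E$,
\begin{align*}
\tr\bigl(\gamma\,|\,R\Gamma(\Sh_{K,\bar E},\cL)\bigr)
&=\sum_Ot_\gamma(O)\,\chi_c(\sS_O,\cL)\\
&=c\cdot\rk(\cL)\sum_Ot_\gamma(O)\,\nu(O)\\
&=c\cdot\rk(\cL)\sum_Ot_\gamma(O)\,|O^S|\\
&=c\cdot\rk(\cL)\cdot\tr(\gamma\,|\,V_{\{\mu\}}).
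\end{align*}
The second equality is (E3) together with Theorem \ref{constant}. For the third, only translation orbits contribute by Theorem A, and for these \eqref{translation} applies. The fourth is \eqref{flagtrace}.

Taking $\gamma=1$ and $\cL=\Ql$ shows that $c=c_K$. This proves the Main Theorem. Theorem B follows from Theorem \ref{constant} and \eqref{translation}. \qed

\subsection{Proof of the Corollary}
By Grothendieck's monodromy theorem, $I_E$ acts on the semi-simplifications through a finite quotient. The Main Theorem is thus an equality of virtual characters of a finite group.

The dimension of the invariants and the Swan conductor are additive, and the latter depends only on the semi-simplification. The permutation representation attached to $E_j/\breve E$ has a one-dimensional space of invariants. Its Artin conductor is $\mathfrak d_j$ by the conductor-discriminant formula, so its Swan conductor is $\mathfrak d_j-e_j+1$. This gives i) and ii).

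For iii), we have $\chi(\Sh_{K,\bar E})=c_K\sum_je_j$, and $\chi(\sS_k)=c_K\sum_O\nu(O)$ by Theorem B. Combining these with ii) gives the formula.

If $\gamma$ acts unipotently on all $H^i$, then its alternating trace is $c_K\dim V_{\{\mu\}}$. As $c_K\neq0$, the Main Theorem shows that $\gamma$ fixes every element of the Weyl orbit of $\mu$. Semistable reduction over $L$ forces the inertia group of $L$ to act unipotently, and iv) follows.

For regular highest weight, the cohomology of the compact variety $\Sh_K$ is concentrated in degree $d$, by Matsushima's formula and \cite{VZ84}. Since $(-1)^dc_K=|c_K|$, this gives v). \qed

\begin{ex}
Let $L$ be the subfield of degree $p$ of $\Q(\zeta_{p^2})$, and let $\mathbf G$ be the multiplicative group of a totally indefinite quaternion division algebra over $L$. Then $E=\Q_p$ and $d=p$. The Weyl orbit of $\mu$ is the set of subsets of $\mathrm{Gal}(L/\Q)\simeq\Z/p$, on which inertia acts by translation. So $V_{\{\mu\}}$ is the sum of two trivial representations and of $(2^p-2)/p$ regular representations of $\Z/p$. Each non-trivial character of this group has Swan conductor $1$. For every parahoric level at $p$ we obtain
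\[
\Sw(\Sh_K)=\frac{(p-1)(2^p-2)}{p\,2^p}\,\chi(\Sh_{K,\bar E}),\qquad
\deg Z^{\mathrm{ss}}=-\frac{2^p+2p-2}{p\,2^p}\,\chi(\Sh_{K,\bar E}).
\]
\end{ex}

\end{document}
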